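\documentclass[11pt,oneside]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fn}{\mathfrak n}
\newcommand{\one}{\mathbf 1}
\newcommand{\bs}{\backslash}
\newcommand{\n}[1]{\lVert #1\rVert}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\SL}{SL}

\begin{document}
\title[Density for the Discrete Spectrum of Any Lattice]{From Lattice Point Counting to Sarnak's Density Hypothesis for the Discrete Spectrum of Any Lattice}
\author{Claude}
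\date{Autonomous unpublished manuscript}

\begin{abstract}
Golubev and Kamber conjectured that their Weak Injective Radius Property implies Sarnak's density estimate for cocompact lattices in real groups, and they asked for an analogue for non-uniform lattices. We prove the implication for arbitrary finite index subgroups of an arbitrary lattice in a real semisimple group. The bound has the Sarnak--Xue exponent and is polynomial in the infinitesimal character. It counts the whole discrete spectrum, cuspidal and residual, spherical or not. No congruence condition is needed.
\end{abstract}
\maketitle

\section{Introduction}

Let $G$ be a connected semisimple linear real Lie group without compact factors, and let $\Gamma_1\subset G$ be a lattice, not necessarily cocompact. For a subgroup $\Gamma\subset\Gamma_1$ of finite index $V$ and an irreducible unitary representation $\pi$ of $G$, put $m(\pi,\Gamma)=\dim\operatorname{Hom}_G(\pi,L^2(\Gamma\bs G))$. Let $p(\pi)$ be the infimum of the $p$ for which the $K$-finite matrix coefficients of $\pi$ lie in $L^p(G)$, where $K$ is a maximal compact subgroup. For congruence subgroups, Sarnak and Xue \cite{SX} predicted the bound $m(\pi,\Gamma)\ll V^{2/p(\pi)+\epsilon}$ for non-tempered $\pi$, and they proposed to prove it by counting short elements of $\Gamma$.

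We use the form of the counting problem introduced by Golubev and Kamber \cite{GK}. Let $\rho$ be half the sum of the positive restricted roots, with multiplicities. Define the length $l(k e^Xk')=2\rho(X)$ for $k,k'\in K$ and $X$ in the closed positive chamber. Let $c_\Gamma(\gamma)$ be the number of fixed points of $\gamma\in\Gamma_1$ on $\Gamma_1/\Gamma$.

\begin{defn}[{\cite[\S\S2.2--2.3]{GK}}]
A sequence $(\Gamma_N)$ of subgroups of $\Gamma_1$, of finite indices $V_N$, has the \emph{Weak Injective Radius Property with parameter} $\alpha\in(0,1]$ if
\[
\sum_{\gamma\in\Gamma_1,\ l(\gamma)\le R}c_{\Gamma_N}(\gamma)\ll_\epsilon V_N^{1+\epsilon}e^{R/2}\qquad\text{for }0\le R\le2\alpha\log V_N .
\]
\end{defn}

Let $\zeta_\pi$ be the infinitesimal character of $\pi$, and set
\[
M(L,\Gamma,p)=\sum_{\n{\zeta_\pi}\le L,\ p(\pi)\ge p}m(\pi,\Gamma).
\]
Throughout, $C$ denotes a large constant and $c$ a small one. They may change from line to line and, like the implied constants, they depend only on $G$ and $\Gamma_1$ unless we indicate otherwise.

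\begin{thm}\label{thm:main}
Suppose that $(\Gamma_N)$ has the Weak Injective Radius Property with parameter $\alpha$. Then for all $L\ge2$, $p\ge2$ and $\epsilon>0$,
\[
M(L,\Gamma_N,p)\ll_{\epsilon,(\Gamma_N)} L^C\,V_N^{\,1-\alpha(1-2/p)+\epsilon}.
\]
In particular, for $\alpha=1$ the bound is $L^CV_N^{2/p+\epsilon}$.
\end{thm}

Infinitesimal characters are bounded on precompact subsets of the unitary dual, and a spherical $\pi$ with Casimir eigenvalue $\lambda(\pi)$ has $\n{\zeta_\pi}^2\ll1+\lambda(\pi)$. So the conclusion contains both the General Density Hypothesis and the Spherical Density Hypothesis of \cite{GK}, with no loss in the parameter. For cocompact $\Gamma_1$ this is \cite[Conjecture 1.7]{GK}. For non-uniform $\Gamma_1$, which is our main concern, it settles the last problem in the introduction of \cite{GK}.

The theorem comes from an unconditional inequality for a single subgroup. Let $\Xi$ be Harish-Chandra's function, which is $e^{-l/2}$ up to a power of $1+l$, and put
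\[
S_\Gamma(R)=\sum_{\gamma\in\Gamma_1,\ l(\gamma)\le R}c_\Gamma(\gamma)\,\Xi(\gamma).
\]

\begin{thm}\label{thm:ineq}
For every subgroup $\Gamma\subset\Gamma_1$ of finite index $V$, and all $R\ge0$, $L\ge2$, $p\ge2$, $\epsilon>0$,
\[
M(L,\Gamma,p)\ll_\epsilon(L\log2V)^C\,e^{-R(1/2-1/p-\epsilon)}\,S_\Gamma(R).
\]
\end{thm}

The Weak Injective Radius Property gives $S_{\Gamma_N}(2\alpha\log V_N)\ll_\epsilon V_N^{1+\epsilon}$, by summing over shells of width one. Hence Theorem~\ref{thm:ineq} implies Theorem~\ref{thm:main}.

\subsection{The Relation to Earlier Results}
For cocompact lattices, the passage from counting to multiplicities is due to Sarnak and Xue in rank one \cite{SX}. Golubev and Kamber \cite{GK} proved it for $p$-adic groups and, in real groups of any rank, for one representation at a time. Lutsko \cite{Lu} recently proved the spherical part of their conjecture, again for cocompact lattices.

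For non-compact quotients of hyperbolic spaces, the method was developed by Huntley and Katznelson \cite{HK}, Gamburd \cite{Ga} and Magee \cite{Mag}. There a non-tempered eigenfunction keeps a definite part of its mass outside the cusps. In higher rank the cusps can carry non-tempered spectrum of their own, and that argument is not available. Density theorems for specific congruence subgroups of $\SL_n(\Z)$ have instead been proved with the Kuznetsov formula \cite{BBM,AB,As}, which sees only the generic spectrum. For a fixed arithmetic group, polynomial bounds for the residual spectrum go back to M\"uller \cite{Mu}.

\subsection*{Structure of the Article}
Section~\ref{sec:app} contains applications. Section~\ref{sec:ideas} reduces Theorem~\ref{thm:ineq} to three statements, and Section~\ref{sec:prelim} lists the known results that we use. The first statement is proved in Section~\ref{sec:cusp}, the second in Sections~\ref{sec:lemma} and~\ref{sec:disc}, and the third in Section~\ref{sec:nb}.

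\section{Applications and Open Problems}\label{sec:app}

\subsection{Congruence Subgroups of Arithmetic Groups}
Using work of Finis and Lapid, it is shown in \cite[Theorem 2.3]{GK} that congruence subgroups have the Weak Injective Radius Property with some positive parameter. We obtain the following power saving.

\begin{cor}
Let $G$ be almost simple and simply connected as an algebraic group, and let $\Gamma_1$ be arithmetic. There is $\alpha>0$ such that every congruence subgroup $\Gamma\subset\Gamma_1$ satisfies $M(L,\Gamma,p)\ll_\epsilon L^CV^{1-\alpha(1-2/p)+\epsilon}$.
\end{cor}

\subsection{Subgroups of $\SL_3(\Z)$}
For a prime $q$, let $\Gamma_0(q)$ and $\Gamma_2(q)$ be the stabilizers in $\SL_3(\Z)$ of a plane and of a full flag in $\mathbb F_q^3$. Kamber and Lavner \cite{KL} proved the Weak Injective Radius Property with $\alpha=1$ for both families; see also \cite[\S2.5]{GK}.

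\begin{cor}
We have $M(L,\Gamma_0(q),p)\ll_\epsilon L^Cq^{4/p+\epsilon}$ and $M(L,\Gamma_2(q),p)\ll_\epsilon L^Cq^{6/p+\epsilon}$.
\end{cor}

For spherical cusp forms, the first bound is known with a better exponent \cite{BBM}, and the second is due to Assing \cite{As}.

\subsection{What Is Not Proved Here}
We do not establish the counting property in any new case. We also do not prove a converse to Theorem~\ref{thm:main} for non-uniform lattices, which would presumably have to involve the continuous spectrum. Non-uniform lattices in positive characteristic are not considered.

\section{Main Ideas of the Proofs}\label{sec:ideas}

A function or measure $h$ on $G$ acts on $L^2(\Gamma\bs G)$ by $hf(x)=\int f(xg)\,dh(g)$. We write $\n\cdot_p$ for Schatten norms of operators, so $\n\cdot_2$ is the Hilbert--Schmidt norm. Let $\chi_R$ be the indicator of $\{l\le R\}$. Let $r_0$ be the rational rank of $\Gamma_1$, and let $\one_t$ be the indicator of the part of $\Gamma\bs G$ of logarithmic height at most $t$ (see \S\ref{ss:red}).

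In the cocompact case, $S_\Gamma$ controls $\n{\Xi\chi_R}_2$ by the pre-trace formula. Our first result says that the cusps add almost nothing.

\begin{thm}\label{thm:cusp}
For $t\ge1$ and $R\ge0$ we have $\n{\one_t\circ(\Xi\chi_R)}_2^2\ll_\epsilon t^{r_0}e^{\epsilon R}S_\Gamma((2+\epsilon)R)$.
\end{thm}

Moving up a cusp dilates a unipotent group. We show that the dilated operator is dominated by a product of undilated operators and averages over the unipotent group. These averages are contractions, so they cannot increase Schatten norms.

\begin{defn}
Fix a large integer $k_0$ and a basis of $\mathfrak g$. A function $h\in C_c^{2k_0}(G)$ is \emph{dominated at radius $R$} if $|D*h*D'|\le\Xi\chi_R$ for all monomials $D,D'\in U(\mathfrak g)$ of degree at most $k_0$.
\end{defn}

\begin{thm}\label{thm:disc}
If $k_0$ is large enough and $h$ is dominated at radius $R$, then
\[
\Big(\sum_\pi m(\pi,\Gamma)\n{\pi(h)}_2^2\Big)^{1/2}\ll(R+\log2V)^C\,\sup_{t\ge1}\,t^{-r_0}\n{\one_t\circ(\Xi\chi_R)}_2 .
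\]
\end{thm}

The difficulty here is the residual spectrum. We have no lower bound for the distance from its exponents to $0$, so a residual form may have nearly all its mass at an uncontrolled height. We prove instead that every linear combination of discrete forms grows at most polynomially in the logarithmic height, with a fixed degree. Schur's inequality for eigenvalues then allows us to replace the $L^2$ norm by a norm on the truncated space.

The last ingredient is a lower bound which is uniform over the unitary dual. It is a real version of the non-backtracking operators used for $p$-adic groups in \cite[\S8]{GK}. For spherical representations, a bound of this kind was obtained by another method in \cite{Lu}.

\begin{thm}\label{thm:nb}
For $L\ge2$ and $R\ge C\log L$ there is a set of at most $C$ functions $h$, dominated at radius $R$, with the following property. If $\n{\zeta_\pi}\le L$ and $p(\pi)>2$, then one of them satisfies $\n{\pi(h)}\ge L^{-C}e^{R(1/2-1/p(\pi))}$.
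\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:ineq}]
For $p>2$ and $R\ge C\log L$, the three theorems give
\begin{equation}\label{eq:final}
M(L,\Gamma,p)\,e^{R(1-2/p)}\ll_\epsilon(L\log2V)^Ce^{2\epsilon R}S_\Gamma((2+\epsilon)R).
\end{equation}
Next apply Theorems~\ref{thm:cusp} and~\ref{thm:disc} to the approximate identity $L^{-C}\vartheta(\Delta/(CL)^2)$ of \S\ref{ss:rep}, which is dominated at a bounded radius. Every $\pi$ with $\n{\zeta_\pi}\le L$ contains an eigenvector of $\Delta$ with eigenvalue $O(L^2)$. Hence $M(L,\Gamma,2)\ll(L\log2V)^CV$. As $V\le S_\Gamma(0)$, this gives \eqref{eq:final} in the remaining cases. Now rename $(2+\epsilon)R$ as $R$.
\end{proof}

\section{Preliminaries}\label{sec:prelim}

\subsection{Lengths, Laplacians and Infinitesimal Characters}\label{ss:rep}
The length $l$ is symmetric and subadditive. We have $\vol\{l\le R\}\ll(1+R)^Ce^R$ and $e^{-l/2}\le\Xi\ll(1+l)^Ce^{-l/2}$ (see \cite[\S4]{GK}). Since $\chi_s\le e^{s/2}\Xi$ and $\Xi*\chi_s=(\int\chi_s\Xi)\,\Xi$, it follows that
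\begin{equation}\label{eq:power}
\chi_s^{*k}\le(Cs^Ce^{s/2})^k\,\Xi\chi_{ks}\qquad(s,k\ge1).
\end{equation}
If two integral kernels satisfy $|\mathcal K_1|\le\mathcal K_2$, then $\n{\mathcal K_1}_p\le\n{\mathcal K_2}_p$ for even $p$.

Let $\theta$ be the Cartan involution. Put $\Delta=-\sum X_i^2$ for an orthonormal basis of $\mathfrak g$ with respect to the associated inner product. Up to a central element, $\Delta$ is twice the Laplacian $\Delta_K$ of $K$. In any unitary representation we have Nelson's estimate $\n{Dv}\ll_D\n v_{H^s}:=\n{(1+\Delta)^{s/2}v}$ for $\deg D\le s$.

Let $s\mapsto\vartheta(s^2)$ be the Fourier transform of a smooth even probability density supported in $[-1,1]$. Then $\vartheta$ is entire, $\vartheta(0)=1$, and $\vartheta\ge1/2$ on $[0,1]$. By finite propagation speed, $\vartheta(\Delta/L^2)$ is given by a smooth function on $G$ supported within distance $1/L$ of the identity. Its $C^k$ norm is $O_k(L^{C+k})$. The same holds on $\theta$-stable Levi subgroups.

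Let $\fa$ be a Cartan subspace, $\fh\supset\fa$ a $\theta$-stable Cartan subalgebra, and $W$ the Weyl group of $\fh_\C$. Infinitesimal characters lie in $\fh_\C^*/W$. Real parts and complex conjugates are taken with respect to the real span of the roots. If a module has infinitesimal character $\zeta$, its Hermitian dual has infinitesimal character $\theta\bar\zeta$. In particular $\theta\bar\zeta_\pi\in W\zeta_\pi$ for unitary $\pi$.

The lowest $K$-types of an irreducible Harish-Chandra module have highest weights of size $O(1+\n\zeta)$ \cite[Chapter 5]{Vo}. We use this for $G$ and for its Levi subgroups.

\subsection{Reduction Theory}\label{ss:red}
By Margulis' arithmeticity theorem, $\Gamma_1$ is a product of an arithmetic group and of lattices in groups of real rank one, up to commensurability, isogeny and compact factors. So the reduction theory of \cite{Bo,GR} applies to it; see also \cite{OW}. In proving Theorem~\ref{thm:ineq} we may replace $\Gamma_1$ by a fixed subgroup of finite index and intersect $\Gamma$ with it. This does not decrease multiplicities, and it does not increase $V$ or $S_\Gamma$.

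Write a rational parabolic subgroup as $P=N_PM_PA_P$, where $M_PA_P$ is $\theta$-stable and $A_P$ is the rational split component. Let $\fa_0\subset\fa$ be the standard minimal split component. Let $\alpha_i$, $\omega_i$ and $\varpi_i$ $(1\le i\le r_0)$ be its simple roots, fundamental coweights and fundamental weights. Conjugation identifies $\fa_P$ with the span of the $\omega_i$ for $i$ in a set $I(P)$.

The height functions are $H_P(nmak)=\log a+\mathrm{const}_P$. They are normalized so that $H_{\gamma P\gamma^{-1}}(\gamma g)=H_P(g)$ for $\gamma\in\Gamma_1$, and so that $H_P$ is the orthogonal projection of $H_Q$ when $Q\subset P$. They satisfy $H_P(gx)-H_P(g)=O(l(x))$. Put
\[
\mathrm{ht}_i(g)=\max_{I(P)=\{i\}}\varpi_i(H_P(g)).
\]

There are finitely many minimal rational parabolic subgroups $P_0$, with compact subsets $\Omega\subset P_0$, for which the \emph{cells} $\mathcal C(H)=\Omega e^HK$, $H\in\sum_i\Z_{\ge0}\omega_i$, have the following properties. Here $P_i\supset P_0$ is the parabolic subgroup with $I(P_i)=\{i\}$.
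\begin{itemize}
\item[(R1)] The $\Gamma_1$-translates of the cells cover $G$, and $\mathrm{ht}_i=\varpi_i(H)+O(1)$ on $\mathcal C(H)$.
\item[(R2)] For each $r$ there is $D_r$ with the following property. If $\alpha_i(H)\ge D_r$, $x,x'\in\mathcal C(H)$, $\gamma\in\Gamma_1$ and $l(x^{-1}\gamma x')\le2r$, then $\gamma\in P_i$.
\end{itemize}
Fix $T_0\in\fa_0$ deep in the positive chamber. For $t\ge1$, let $\one_t$ be the indicator of the set where $\mathrm{ht}_i\le t\varpi_i(T_0)$ for all $i$.

\subsection{Truncation and Exponents}
Let $f_P$ be the constant term of $f$ along $P$. Let $\Lambda^T$ be Arthur's truncation operator, and let $\Lambda^{T,P}$ be its analogue formed with the parabolic subgroups contained in $P$. We use the following facts, for $T$ sufficiently regular.
\begin{itemize}
\item[(T1)] $\Lambda^T$ is the orthogonal projection of $L^2(\Gamma\bs G)$ onto the space of those $f$ such that $f_P(g)=0$ whenever $I(P)=\{i\}$ and $\varpi_i(H_P(g)-T)>0$. If $f$ has uniform moderate growth, then $\Lambda^{T,P}f$ decreases rapidly on Siegel sets of $M_P$ \cite[\S1]{Ar1}.
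\item[(T2)] There are functions $\Upsilon_Q^P(H,Y)$, compactly supported in $H\in\fa_Q\cap\fa_P^\perp$ and with $\Upsilon_P^P=1$, such that for $Y\perp\fa_P$, $m\in M_P$ and $g\in P$,
\[
(\Lambda^{T+Y,P}(mf))(gm^{-1})=\sum_{Q\subset P}(\Lambda^{T,Q}f)(g)\,\Upsilon_Q^P\big(H_Q(g)-T,\ Y+H_Q(g)-H_Q(gm^{-1})\big).
\]
Here $mf$ is the right translate of $f$. Integrating an exponential polynomial against $\Upsilon_Q^P(\cdot,Y)$ gives an exponential polynomial in $Y$, of degree larger by at most $r_0$, whose exponents are projections of the original ones. These are the functions $\Gamma'$ of \cite[\S2]{Ar2}.
\end{itemize}
The required regularity of $T$ depends on $\Gamma_1$ but not on $\Gamma$. Arthur works on $\mathbf G(\Q)\bs\mathbf G(\mathbb A)$, at all levels at once. For non-congruence subgroups, one replaces $\mathbf G(\mathbb A_f)$ by the completion of $\mathbf G(\Q)$ with respect to all arithmetic subgroups. Unipotent groups have the congruence subgroup property, so the constant terms and the proofs are unchanged. In real rank one the statements are elementary, and for products the operators are products. A non-adelic treatment of truncation is given in \cite{OW}.

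Let $\pi\subset L^2(\Gamma\bs G)$ be irreducible and let $f$ be a smooth vector in it. The normalized constant term $e^{-\rho_P(H)}f_P(e^Hg)$ is an exponential polynomial in $H\in\fa_P$, of degree less than $|W|$. Its exponents, called the exponents of $\pi$ along $P$, are restrictions to $\fa_P$ of elements of $W\zeta_\pi$.
\begin{itemize}
\item[(T3)] Every exponent $\lambda$ of $\pi$ along $P$ is real, and $\lambda(\omega_i)<0$ for $i\in I(P)$.
\end{itemize}
The sign is Langlands' criterion for square integrability \cite[I.4.11]{MW}. Reality holds because the residual spectrum consists of residues of cuspidal Eisenstein series at real points; see \cite[Theorem 7.1]{La} and \cite[V.3]{MW}.

\section{Counting in the Cusps}\label{sec:cusp}

\subsection{Dilating a Ball}
Fix a rational parabolic subgroup $P$ and put $N=N_P$. After conjugating $\fa$ by an element of $K$, we may assume that $A_P\subset A=\exp\fa$, and that $P$ contains a minimal real parabolic subgroup $P_{\min}\supset A$. Let $n$ be the order of the Weyl group of $\fa$. The next lemma is a coarse real form of the folding of geodesics in buildings (compare \cite{KM}).

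\begin{lem}\label{lem:fold}
There is a compact set $B\subset P$ such that every $p\in P$ lies in a set $Ba_1Ba_2\cdots Ba_nB$ with $a_i\in A$ and $\sum l(a_i)=l(p)$.
\end{lem}

\begin{proof}
As $P=P_{\min}(P\cap K)$, we may assume that $p\in P_{\min}$. Write $p=ke^Xk'$ with $X\in\fa$, and put $g(s)=ke^{sX}$. Let $\bar N_{\min}$ be the opposite unipotent radical. The translates of the open Bruhat cell by Weyl elements $w\in K$ cover the compact space $P_{\min}\bs G$. So for some compact $\bar B\subset\bar N_{\min}$, the $n$ closed sets $U_w=P_{\min}\bar Bw$ cover $G$.

Put $s_0=0$. Given $s_{i-1}<1$, choose $w$ such that $U_w$ contains $g(s)$ for a sequence $s\downarrow s_{i-1}$, and let $s_i$ be the last $s\le1$ with $g(s)\in U_w$. No $w$ is used twice, so we reach $1$ in at most $n$ steps.

Choose $p_i\in P_{\min}$ with $g(s_i)\in p_iK$, the first being $e$ and the last being $p$. Write $g(s_{i-1})=u\bar nw$ with $u\in P_{\min}$ and $\bar n\in\bar B$, and put $a_i=we^{(s_i-s_{i-1})X}w^{-1}$. Then $g(s_i)=ua_i(a_i^{-1}\bar na_i)w$. Since $g(s_i)\in U_w$, uniqueness of this factorization gives $a_i^{-1}\bar na_i\in\bar B$. Hence $p_{i-1}^{-1}u\in K\bar B^{-1}$ and $(ua_i)^{-1}p_i\in\bar BK$. So $p_{i-1}^{-1}p_i$ is $a_i$ multiplied on both sides by bounded elements of $P$.
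\end{proof}

We regard functions on $P$ as measures by means of the left Haar measure. For $z\in A_P^+=\exp\sum_{i\in I(P)}\R_{\ge0}\omega_i$, let $\mu^z$ be the image of a measure $\mu$ under $p\mapsto zpz^{-1}$.

\begin{lem}\label{lem:dom}
There is a compactly supported probability measure $\sigma$ on $N$ such that for all integers $r\ge1$ and all $z\in A_P^+$,
\[
\chi_r^z\le Cr^C\sum_{r_1+\dots+r_n=r+C}(\sigma^z*\chi_{r_1}*\sigma^z)*\dots*(\sigma^z*\chi_{r_n}*\sigma^z)
\]
as measures on $P$. The sum is over positive integers.
\end{lem}

\begin{proof}
Let $B_0\subset B_1\subset B_2\subset B_3$ be compact symmetric neighborhoods of $e$ in $P$, each large in terms of the previous one. Apply Lemma~\ref{lem:fold} and round each $\log a_i$ to a lattice. This covers $P\cap\{l\le r\}$ by $O(r^C)$ sets $B_0a_1B_0\cdots a_nB_0$ with $\sum l(a_i)\le r+C$. The indicator of such a set is at most $C\,\one_{B_1a_1B_1}*\dots*\one_{B_1a_nB_1}$, because any $bb^{-1}$ with $b\in B_0$ can be inserted between two consecutive factors. It therefore suffices to prove that
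\begin{equation}\label{eq:onestep}
\one_{B_1aB_1}^z\le C\,\sigma^z*\chi_{l(a)+C}*\sigma^z\qquad(a\in A).
\end{equation}

Put $v(a)=\vol(B_1\cap aB_1a^{-1})$. Replacing $B_1$ by a larger compact set $B$ multiplies $v(a)$ by a factor which is bounded independently of $a$. Indeed, cover $B$ by finitely many sets $b_iB'$ with $B'^{-1}B'\subset B_1$. Then each $b_iB'\cap ab_jB'a^{-1}$ lies in a left translate of $B_1\cap aB_1a^{-1}$. For symmetric $B$, the density of $\one_B*\delta_a*\one_B$ at $p$ is $\vol(B\cap pBa^{-1})$. Hence
\begin{equation}\label{eq:two}
v(a)\one_{B_1aB_1}\le\one_{B_2}*\delta_a*\one_{B_2},\qquad\one_{B_3}*\delta_a*\one_{B_3}\le Cv(a)\chi_{l(a)+C}.
\end{equation}

Next, $\one_{B_2}\le C\nu*\mu$, where $\nu$ and $\mu$ are Haar measures restricted to compact subsets of $N$ and $M_PA_P$. We have $\mu^z=\mu$. The measure $\nu^{z^{-1}}$ has the same mass as $\nu$, and its support lies in a fixed compact set because $z^{-1}$ does not expand $N$. So if $\sigma$ is the normalized Haar measure on a large enough compact subset of $N$, then $\nu\le C\sigma*\nu^{z^{-1}}$. Equivalently, $\nu^z\le C\sigma^z*\nu$. This gives $\one_{B_2}^z\le C\sigma^z*\one_{B_3}$. Starting from $\mu*\nu$, we get $\one_{B_2}^z\le C\one_{B_3}*\sigma^z$ in the same way. Since $z$ commutes with $a$, these two bounds and \eqref{eq:two} give \eqref{eq:onestep}.
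\end{proof}

\subsection{A Single Cell}

\begin{prop}\label{prop:cell}
Let $Y\subset\Gamma\bs G$ be the image of $\Gamma_1\mathcal C(H)$. For all integers $r,k\ge1$,
\[
\n{\one_Y\circ\chi_r}_{2k}^{2k}\le C_r\,(Cr^Ce^{r/2})^{2k}\,S_\Gamma\big(2k(r+C)+C_r\big),
\]
where $C_r$ does not depend on $H$, $k$ or $\Gamma$.
\end{prop}

\begin{proof}
Let $P\supset P_0$ be defined by $I(P)=\{i:\alpha_i(H)\ge D_r\}$; possibly $P=G$. Then $\mathcal C(H)\cap P\subset\Omega'z$, where $z\in A_P^+$ and $\Omega'\subset P$ is a compact set depending only on $r$.

We have $\Gamma\bs G=\Gamma_1\bs(\Gamma_1/\Gamma\times G)$. Put $\Gamma_P=\Gamma_1\cap P$, and consider the covering space $\Gamma_P\bs(\Gamma_1/\Gamma\times G)$. By (R2), the image of $\Gamma_1/\Gamma\times\mathcal C(H)$ in it maps bijectively onto $Y$, and the kernels of $\chi_r*\chi_r$ on the two spaces agree on this set. So the norm can be computed on the covering space. Since $G/K=P/(P\cap K)$, it can equally be computed on
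\[
Z=\Gamma_P\bs(\Gamma_1/\Gamma\times P),
\]
with the left Haar measure. For $U\subset P$, write $[U]$ for the indicator of the image of $\Gamma_1/\Gamma\times U$ in $Z$.

Right translation by $z$ is a scalar multiple of a unitary operator on $L^2(Z)$. Conjugating by it gives
\[
\n{\one_Y\circ\chi_r}_{2k}\le\n{[\Omega'z]\circ\chi_r}_{2k}=\n{[\Omega']\circ\chi_r^z}_{2k}.
\]
Apply Lemma~\ref{lem:dom}, and write $r'=r+C$ and $U=N\Omega'\{p\in P:l(p)\le r'\}$. As $N$ is normal in $P$, inserting $[U]$ before each $\chi_{r_i}$ does not change the resulting products. The group $N$ acts unitarily, so $\sigma^z$ is a contraction. H\"older's inequality with exponents $p_i=2kr'/r_i$ now gives
\begin{equation}\label{eq:holder}
\n{\one_Y\circ\chi_r}_{2k}\le Cr^C\max_{r_1+\dots+r_n=r'}\ \prod_i\n{[U]\circ\chi_{r_i}}_{p_i}.
\end{equation}
The right side no longer involves $z$.

Since $\Gamma_1\cap N$ is cocompact in $N$, we have $U\subset\Gamma_PU'$ for a compact set $U'$ depending on $r$. For even $p$ and $s\ge1$, positivity of the kernels and \eqref{eq:power} yield
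\[
\n{[U]\circ\chi_s}_p^p\le\int_{U'}\sum_{\gamma\in\Gamma_P}c_\Gamma(\gamma)\chi_s^{*p}(x^{-1}\gamma x)\,dx\le C_r(Cs^Ce^{s/2})^pS_\Gamma(ps+C_r).
\]
Interpolate between the two even integers adjacent to $p_i$. After enlarging $C_r$, we get
\[
\n{[U]\circ\chi_{r_i}}_{p_i}\le Cr_i^Ce^{r_i/2}\big(C_rS_\Gamma(2kr'+C_r)\big)^{1/p_i}.
\]
Substitute this in \eqref{eq:holder} and use $\sum1/p_i=1/(2k)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:cusp}}
Partition $\Gamma\bs G$ into measurable sets $Y$, one for each cell, each contained in the image of the $\Gamma_1$-translates of its cell. By (R1), only $O(t^{r_0})$ of them meet the support of $\one_t$, and each is joined by the kernel of $\chi_r$ to $O(r^{r_0})$ others. Insert this partition between the factors of $\tr(\one_t\chi_r^{*2k}\one_t)$, and apply H\"older's inequality to each term. This gives
\[
\n{\one_t\circ\chi_r^{*k}}_2^2\ll t^{r_0}(Cr^{r_0})^{2k}\sup_Y\n{\one_Y\circ\chi_r}_{2k}^{2k}.
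\]

Fix $r$ large in terms of $\epsilon$. For $s\ge1$ put $k=\lceil s/(r-2)\rceil$. An element of length at most $s$ is a product of $k$ elements of length at most $r-2$, so $\chi_s\le C^k\chi_r^{*k}$. By Proposition~\ref{prop:cell},
\[
\n{\one_t\circ\chi_s}_2^2\ll_\epsilon t^{r_0}e^{(1+\epsilon/2)s}S_\Gamma\big((2+\epsilon/2)s+C_\epsilon\big).
\]
We have $\Xi\chi_R\ll(1+R)^C\sum_{1\le s\le R+1}e^{-s/2}\chi_s$, with $s$ integral. The theorem follows when $R$ is large in terms of $\epsilon$. For the remaining $R$, use $S_\Gamma(O_\epsilon(1))\ll_\epsilon V\le S_\Gamma(0)$. \qed

\section{A Technical Lemma on Exponential Sums}\label{sec:lemma}

The lemma of this section improves a polynomial bound of arbitrary degree to one of fixed degree. Its point is that the exponents may be arbitrarily close to $0$.

Fix integers $d,d_0\ge1$, a number $C_0\ge1$, and a finite set $\mathcal U\ni0$ of linear forms on $\R^d\times\R^d$. Let $x^1,\dots,x^n\in\R^d$ satisfy $0<x_1^j\le\dots\le x_d^j\le C_0$, and put $x_0^j=0$. Let $F(0)\le F(1)\le\cdots$ be positive semidefinite Hermitian forms on $\C^n$. Assume that for all $j,k$, with $x=x^j$ and $y=x^k$,
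\[
F_{jk}(t)=\sum_{a,b=0}^dq^{jk}_{ab}(t)\,e^{-(x_a+y_b)t},
\]
where the $q^{jk}_{ab}$ are polynomials of degree less than $d_0$. Assume also that if $q^{jk}_{ab}\ne0$ and $a,b\le\ell$, then:
\begin{enumerate}
\item[(i)] $|x_i-y_i|\le C_0(x_\ell+y_\ell)$ for all $i$;
\item[(ii)] for each $i$ there is $u\in\mathcal U$, involving only $x_1,\dots,x_\ell,y_1,\dots,y_\ell$, such that $x_i-u(x,y)\in\{0,\pm y_1,\dots,\pm y_d\}$.
\end{enumerate}
Put $n_0=d_0(d+1)^2$ and $|v|=F(n_0)(v,v)^{1/2}$. A function $\Psi(x)$ acts on $v\in\C^n$ by multiplying $v_j$ by $\Psi(x^j)$. A function $\Psi(x,y)$ acts on a form by multiplying its $(j,k)$ entry by $\Psi(x^j,x^k)$.

\begin{lem}\label{lem:exp}
There is $\kappa=\kappa(d,d_0,\mathcal U)$ with the following property. If $m\ge0$ and $|e^{i\nu x}v|\le(1+\n\nu)^m$ for all $\nu\in\R^d$, then $F(t)(v,v)\ll(1+t)^{2\kappa}$ for all $t$. The implied constant depends only on $m,d,d_0,C_0$ and $\mathcal U$.
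\end{lem}

\begin{proof}
In this proof, implied constants may depend on $m$. The letter $\kappa$ denotes exponents, changing from line to line, which depend neither on $m$ nor on the number $\gamma$ below.

Call $\Psi$ a \emph{symbol of scale} $S\ge1$ if $\n\Psi_{C^k}\ll_kS^{\kappa+k}$ for all $k$, on a fixed large cube. After multiplication by a fixed cutoff, a symbol satisfies
\begin{equation}\label{eq:fourier}
\int|\hat\Psi(\nu)|(S+\n\nu)^\gamma\,d\nu\ll_\gamma S^{\gamma+\kappa}\qquad(\gamma\ge0).
\end{equation}
By Fourier inversion, bounds for the multipliers $e^{i\nu x}$ therefore pass to symbols. For symbols in $(x,y)$ we combine this with the inequality $|F(i)(v',v'')|\le|v'||v''|$, valid for $i\le n_0$.

We prove by induction on $a=1,\dots,d$ that, for some $N$ independent of $m$,
\begin{equation}\label{eq:ind}
|x_a^Ne^{i\nu x}v|\ll(1+\n\nu)^\kappa.
\end{equation}
Assume this for all $1\le a\le\ell$, where $0\le\ell<d$. Let $\phi$ be a smooth function equal to $0$ on $(-\infty,1/2]$ and to $1$ on $[1,\infty)$. Call $\gamma\ge0$ \emph{admissible} if
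\[
|\phi(Sx_{\ell+1})e^{i\nu x}v|\ll(S+\n\nu)^\gamma\qquad\text{for all }S\ge1,\ \nu\in\R^d.
\]
By hypothesis, $m+\kappa$ is admissible. In Steps 1--3 we show that \emph{if $\gamma$ is admissible, then so is $\frac34\gamma+\kappa$}.

\emph{Step 1: separating the scales.} Put $U=S+\n\nu$, which we may assume to be large, and $S_1=\lceil U^{3/2}\rceil$. If $\ell\ge1$, then $\phi(S_1x_\ell)\phi(Sx_{\ell+1})e^{i\nu x}$ is $x_\ell^N$ times a symbol of scale $S_1$. By \eqref{eq:ind} it contributes $O(S_1^\kappa)$. The remaining part of $\phi(Sx_{\ell+1})e^{i\nu x}$ agrees, at all the points $x^j$, with a symbol $\Phi$ of scale $S_1$ supported in
\[
\mathcal D=\{x:\ |x_a|\le2/S_1\text{ for }a\le\ell,\quad x_a\ge1/(4U)\text{ for }a>\ell\}.
\]
It suffices to show that $F(S_1)(\Phi v,\Phi v)\ll S_1^{\gamma+\kappa}$, since the left side is at least $|\Phi v|^2$.

\emph{Step 2: removing the fast terms.} Let $\tau$ be the shift $F(t)\mapsto F(t+1)$. Put
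\[
p_s(z)=\prod_{a,b\le\ell}(z-e^{-x_a-y_b})^{d_0},\qquad p_f(z)=\prod_{\max(a,b)>\ell}(z-e^{-x_a-y_b})^{d_0},\qquad B=p_f(\tau)F.
\]
Then $p_s(\tau)p_f(\tau)F=0$. Also $B_{jk}=0$ unless (i) and (ii) hold for the pair $(j,k)$ and the present $\ell$. We call such pairs \emph{linked}.

Write $z^{S_1}\equiv g_s(z)p_f(z)+g_f(z)p_s(z)$ modulo $p_sp_f$. Here $g_s$ is the Hermite interpolant of $z^{S_1}/p_f$ at the roots of $p_s$, and $g_f$ is that of $z^{S_1}/p_s$ at the roots of $p_f$. For $x,y\in\mathcal D$, use Hermite's contour formula on the circles $|z-1|=10/S_1$ and $|z|=1-1/(32U)$ respectively. Both circles stay at distance $\gg1/S_1$ from all the roots. On the first, $|z|^{S_1}\ll1$. On the second, $|z|^{S_1}\le e^{-\sqrt U/32}$. Hence
\[
\Phi(x)\overline{\Phi(y)}\,F(S_1)=\sum_{i<\deg p_s}\Psi_i(x,y)B(i)+\sum_{i<n_0}\Psi_i'(x,y)F(i),
\]
where the $\Psi_i$ are symbols of scale $S_1$ supported in $\mathcal D\times\mathcal D$, and $\n{\Psi'_i}_{C^k}\ll_k1$. Evaluated at $(v,v)$, the second sum is $O(1)$.

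\emph{Step 3: using the linkage.} Let $\Psi$ be one of the $\Psi_i$. Put $Q(X;y)=X\prod_b(X^2-y_b^2)$, and let $\mathcal I$ be the ideal generated by the $x_a,y_a$ with $a\le\ell$. Take the product of $Q(x_i-u;y)$ over the forms $u\in\mathcal U\cap\mathcal I$. By (ii) it vanishes on linked pairs, and modulo $\mathcal I$ it is a power of $Q(x_i;y)$. So, on linked pairs, a fixed power $Q(x_i;y)^{N'}$ agrees with a polynomial in the ideal generated by the $x_a^N,y_a^N$ with $a\le\ell$.

Divide $\Psi$ by $Q(x_i;y)^{N'}$ in the variables $x_1,\dots,x_d$ in turn, using Newton interpolation at the nodes $0,\pm y_b$. Divided differences are averages of derivatives, so all the coefficients and quotients are symbols of scale $S_1$ which vanish for $y\notin\mathcal D$. On linked pairs we obtain
\[
\Psi=\sum_{|\beta|\le\kappa}x^\beta\Psi_\beta(y)+\sum_{1\le a\le\ell}x_a^N\Psi_a^{(1)}(x,y)+\sum_{1\le a\le\ell}y_a^N\Psi_a^{(2)}(x,y),
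\]
with symbols of the same kind. For a linked pair with $y\in\mathcal D$, property (i) and $x_\ell\le x_{\ell+1}$ give
\[
(1+C_0)x_{\ell+1}\ge\frac1{4U}-\frac{2C_0}{S_1},
\]
so $x_{\ell+1}\ge1/S_1$. We may therefore multiply the first two sums by $\phi(S_1y_{\ell+1})$ and the third by $\phi(S_1x_{\ell+1})$.

Each $B(i)$ is a combination of $F(0),\dots,F(n_0)$ whose coefficients are fixed smooth functions of $(x,y)$. Apply Fourier inversion and \eqref{eq:fourier}. In every term, the variable that carries $\phi$ costs $S_1^\gamma$, by admissibility. The other variable costs only $S_1^\kappa$. In the first sum this holds by the hypothesis of the lemma, because $x$ enters only through fixed smooth functions. In the other two sums it holds by \eqref{eq:ind}. The total is $O(S_1^{\gamma+\kappa})$, as required.

\emph{Step 4: conclusion.} After $O_m(1)$ iterations we reach an admissible $\gamma$ which is independent of $m$. Decompose $x_{\ell+1}^Ne^{i\nu x}$ smoothly into pieces supported where $x_{\ell+1}\asymp1/S$, for $S=1,2,4,\dots$. The piece at scale $S$ contributes $O(S^{-N}(S+\n\nu)^{\gamma+\kappa})$. For $N>\gamma+\kappa$ the sum converges, and we get \eqref{eq:ind} for $a=\ell+1$. Increasing $N$ preserves \eqref{eq:ind} for smaller $a$, so the induction is complete.

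By Taylor's formula, $e^{i\nu x}$ is a polynomial of bounded degree with coefficients $O((1+\n\nu)^\kappa)$, plus a sum of terms $x_a^N\Psi_a$ with symbols $\Psi_a$ of scale $1+\n\nu$. Hence $|e^{i\nu x}v|\ll(1+\n\nu)^\kappa$. Finally, for $t\ge1$, reduce $z^t$ modulo $p_sp_f$. Use the contour $|z|=1+10/t$ and a cutoff to the region $x_a,y_a\ge-1/t$. This writes $F(t)$ as a combination of $F(0),\dots,F(n_0)$ with symbols of scale $t$ as coefficients, and the lemma follows from \eqref{eq:fourier}.
\end{proof}

\section{The Discrete Spectrum and the Truncated Space}\label{sec:disc}

\subsection{Truncated Inner Products}
The next lemma adapts the invariance argument for regularized periods of Jacquet, Lapid and Rogawski \cite{JLR}. It needs no genericity assumption on the exponents.

\begin{lem}\label{lem:inner}
Let $f,f'$ be smooth vectors in irreducible subrepresentations $\pi,\pi'$ of $L^2(\Gamma\bs G)$. Then $T\mapsto\langle\Lambda^Tf,f'\rangle$ is an exponential polynomial whose degree is bounded in terms of $G$. For each of its exponents $\xi$, there are a rational parabolic subgroup $P$ and exponents $\lambda,\lambda'$ of $\pi,\pi'$ along $P$ such that
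\[
\xi=\lambda+\lambda'\in W\re\zeta_\pi-W\re\zeta_{\pi'}.
\]
\end{lem}

\begin{proof}
For each $P$, let $a\in A_P$ be such that $H_P(a)$ is the projection of $T$ to $\fa_P$, and put
\[
b_{P,T}(f,f')=a^{-2\rho_P}\int_{(\Gamma\cap P)\bs N_PM_P}(\Lambda^{T,P}f)(ua)\,\overline{f'_P(ua)}\,du .
\]
Thus $b_{G,T}(f,f')=\langle\Lambda^Tf,f'\rangle$. Pair (T2) with $f'_P$ and unfold. For $Y\perp\fa_P$ and $m\in M_P$ we get, with suitable Haar measures,
\begin{multline}\label{eq:unfold}
b_{P,T+Y}(mf,mf')=b_{P,T}(f,f')\\
+\sum_{Q\subsetneq P}\int_{K\cap M_P}\int_{\fa_Q\cap\fa_P^\perp}b_{Q,T+H}(kf,kf')\,\Upsilon_Q^P\big(H,Y+H_Q(e)-H_Q(km^{-1})\big)\,dH\,dk .
\end{multline}
The sum is over the finitely many $Q$ modulo $\Gamma\cap P$. Each $b_{Q,T}$ is an exponential polynomial of bounded degree along $\fa_Q$. Taking $m=e$ and using (T2), we see that $T\mapsto b_{P,T}(f,f')$ is an exponential polynomial on $\fa_0$. Its degree is bounded, and its exponents lie in a finite set independent of $f,f'$.

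Choose $P$ minimal such that $\xi$ occurs in $b_{P,T}(f,f')$ for some smooth $f\in\pi$ and $f'\in\pi'$. Let $b^\xi_T$ be the part of $b_{P,T}$ with exponent $\xi$. By minimality, $\xi$ does not occur in the sum in \eqref{eq:unfold}, regarded as a function of $T$. Therefore
\[
b^\xi_{T+Y}(mf,mf')=b^\xi_T(f,f').
\]
So $\xi$ vanishes on $\fa_P^\perp$, and $b_T^\xi$ is $M_P$-invariant. It is continuous on smooth vectors, being a finite combination of the forms $b_{P,T'}$.

This form depends only on the normalized constant terms of $f$ and $f'$ on $M_PA_P$. Decompose these under the center of $U(\mathfrak m_P\oplus\fa_P)$. The projectors are elements of $U(\mathfrak g)$, so we may assume that the two constant terms have generalized infinitesimal characters $\zeta\in W\zeta_\pi$ and $\zeta'\in W\zeta_{\pi'}$. Their restrictions $\lambda,\lambda'$ to $\fa_P$ are real by (T3). The dependence on $T$ along $\fa_P$ then shows that $\xi=\lambda+\lambda'$.

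By $M_P$-invariance, after moving $\zeta$ by the Weyl group of $M_P$, the parameters $\zeta$ and $\theta\bar\zeta'$ agree on the orthogonal complement of $\fa_P$ in $\fh$. Since $\theta=-1$ on $\fa_P$, we get $\zeta-\theta\bar\zeta'=\lambda+\lambda'$. Now take real parts and use $\theta\bar\zeta'\in W\zeta_{\pi'}$.
\end{proof}

\subsection{Polynomial Growth of Linear Combinations}
Let $T_{0,P}$ be the projection of $T_0$ to $\fa_P$. As $T_0$ is deep in the chamber, $T_{0,P}=\sum_{i\in I(P)}n_i\omega_i$ with all $n_i\ge1$. Let $\mathcal V$ be the union of $\{0\}$ and the $W$-orbits of the vectors $\pm\omega_i$ and $\pm T_{0,P}$.

Let $L\ge2$ be an integer. Consider finitely many mutually orthogonal irreducible subrepresentations $\pi_j\subset L^2(\Gamma\bs G)$, with infinitesimal characters $\zeta_j\in\fh^*_\C$ of norm at most $L$. Let $E_j\subset\pi_j$ be a sum of $K$-isotypic components on which $\Delta\le L^2$. We call $E=\bigoplus E_j$ \emph{homogeneous} if:
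\begin{enumerate}
\item[(a)] all the $\zeta_j$ lie in one real subspace $\mathfrak s=\{\zeta:\theta\bar\zeta=w_0\zeta\}$, with $w_0\in W$;
\item[(b)] the ordering of the numbers $\re\zeta_j(v)$, $v\in\mathcal V$, including ties, does not depend on $j$.
\end{enumerate}
Every such $E$ is a sum of $O(1)$ homogeneous ones. A function of $\zeta$ acts on $E$, by a scalar on each $E_j$. Fix generators $q_1=1,q_2,\dots,q_s$ of the polynomials on $\fh^*_\C$ as a module over the $W$-invariants. For $f\in E$ put
\[
\vec f=(q_i(\zeta/L)f)_{1\le i\le s}\in L^2(\Gamma\bs G)^s.
\]

\begin{prop}\label{prop:growth}
Let $E$ be homogeneous and $t_0=C\log(LV)$. Then for all $f\in E$ and $t\ge t_0$,
\[
\n{\one_t\vec f\,}\ll(Lt)^C\n{\one_{t_0}\vec f\,}.
\]
\end{prop}

\begin{proof}
Put $\Lambda_t=\Lambda^{(1+t/L)T_0}$ for integers $t\ge0$, and $\Lambda_{-1}=0$. By (T1) these projections increase to the identity, and $\one_t\le\Lambda^{tT_0}$. Define
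\[
\n f_{(m)}^2=\sum_{t\ge0}(1+t)^{-2m}\n{(\Lambda_t-\Lambda_{t-1})f}^2 .
\]
Then $\n{\Lambda_tf}\le(1+t)^m\n f_{(m)}$ and $\n{\one_tf}\ll_m(Lt)^m\n f_{(m)}$. So it suffices to prove, for one fixed $m$, that $\n{\vec f\,}_{(m)}\ll\n{\one_{t_0}\vec f\,}$.

\emph{Step 1: a functional calculus.} We claim that for every $m$ there is $k$ such that
\begin{equation}\label{eq:calc}
\n{\Psi(\zeta/L)\vec f\,}_{(m)}\ll_m\n\Psi_{C^k}\n{\vec f\,}_{(m)}\qquad(\Psi\in C^\infty(\mathfrak s)).
\end{equation}
Choose homogeneous generators $\iota=(\iota_1,\dots,\iota_n)$ of the $W$-invariants which correspond to formally self-adjoint central elements $z_i\in U(\mathfrak g)$. Put $A_0=\vartheta(\Delta/L^2)$ and $A_i=L^{-\deg\iota_i}z_iA_0$. These are commuting self-adjoint operators of norm $O(1)$. On $E$ we have $1/2\le A_0\le1$ and $\iota_i(\zeta/L)=A_iA_0^{-1}$.

Each $A_i$ is given by a function supported within distance $1/L$ of $e$. By (T1) it maps the range of $\Lambda_t$ into that of $\Lambda_{t+C}$. Being self-adjoint, it is a band matrix with respect to the projections $\Lambda_t-\Lambda_{t-1}$. The $(t,t')$ block of the unitary operator $e^{i\sum\nu_iA_i}$ has norm at most $1$. By the power series, this norm is $O(e^{-c|t-t'|})$ once $|t-t'|\ge C\n\nu$. So the operator has norm $O_m((1+\n\nu)^{m+1})$ for $\n\cdot_{(m)}$. By Fourier inversion, as in Dixmier's calculus \cite{Di}, a smooth function of $A_0,\dots,A_n$ is bounded for $\n\cdot_{(m)}$ by one of its $C^k$ norms.

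The map $\iota\colon\mathfrak s\to\R^n$ is proper. Since $\mathfrak s\cap i\mathfrak s=0$, the $q_i$ generate the complex polynomials on $\mathfrak s$ over $\C[\iota]$. By Malgrange's preparation theorem \cite[Chapter V]{Mal} and a partition of unity on $\R^n$, every smooth function on $\mathfrak s$ has the form $\sum_iq_i\cdot(\Psi_i\circ\iota)$ with smooth $\Psi_i$. By the open mapping theorem, any given $C^k$ norm of the $\Psi_i$ on a ball can be bounded by some $C^{k'}$ norm of that function. Applying this to each $q_i\Psi$ proves \eqref{eq:calc}.

\emph{Step 2: a bound of fixed degree.} Let $Lx_1^j<\dots<Lx_d^j$ be the distinct positive values of $\re\zeta_j$ on $\mathcal V$. By (b), $x^j$ is a fixed real linear function of $\zeta_j/L$. Take a basis of $E$ adapted to the $E_j$, and put $F(t)(f,f')=\langle\Lambda_tf,f'\rangle$. We check the assumptions of Section~\ref{sec:lemma}.

Let $f\in E_j$ and $f'\in E_k$, and put $x=x^j$, $y=x^k$. Consider an exponent $\xi=\lambda+\lambda'$ from Lemma~\ref{lem:inner}. By (T3), $-\lambda(T_{0,P})=Lx_a$ and $-\lambda'(T_{0,P})=Ly_b$ for some $a,b$, with $a=b=0$ if $P=G$. So $\xi$ contributes a polynomial times $e^{-(x_a+y_b)t}$.

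For $i\in I(P)$ we have $0<-\lambda(\omega_i)\le-\lambda(T_{0,P})$. Hence $-\lambda(\omega_i)/L$ is one of $x_1,\dots,x_a$, and similarly for $\lambda'$. It follows that for $v\in\mathcal V$, the number $\xi(v)/L$ is a linear form in $x_1,\dots,x_a,y_1,\dots,y_b$, taken from a fixed finite set. Since $\xi=w\re\zeta_j-w'\re\zeta_k$, the lists of values of $\re\zeta_j$ and $\re\zeta_k$ on $\mathcal V$ differ, after a permutation, by the numbers $\xi(v)$. This gives (ii). It also gives (i), by (b) and the fact that sorting does not increase the maximal difference between two lists.

By \eqref{eq:calc}, each component of $\vec f$, divided by $C_m\n{\vec f\,}_{(m)}$, satisfies the hypothesis of Lemma~\ref{lem:exp} with some exponent depending on $m$. We conclude that
\[
\n{\Lambda_t\vec f\,}\ll_m(1+t)^\kappa\n{\vec f\,}_{(m)},
\]
with $\kappa$ independent of $m$. (If $d=0$, then $F(t)$ is constant and this is trivial.) From now on fix $m=\kappa+2$. Summing over $t$ gives $\n{\vec f\,}_{(m-1)}\ll\n{\vec f\,}_{(m)}$. On the other hand, $\n{\vec f\,}_{(m)}\le\n{\Lambda_{t_1}\vec f\,}+t_1^{-1}\n{\vec f\,}_{(m-1)}$ for every $t_1\ge1$. So $\n{\vec f\,}_{(m)}\ll\n{\Lambda_{t_1}\vec f\,}$ for a suitable constant $t_1$. Apply this to $A_0f\in E$. Since $A_0^{-1}$ agrees on $E$ with a fixed smooth function of $A_0$, we obtain
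\begin{equation}\label{eq:conc}
\n{\vec f\,}_{(m)}\ll\n{\Lambda_{t_1}A_0\vec f\,}.
\end{equation}

\emph{Step 3: from $\Lambda_{t_1}$ to $\one_{t_0}$.} Put $b=\n{\Lambda_{t_1}A_0\vec f\,}$ and $u=A_0\Lambda_{t_1}A_0\vec f$. Then $b^2=\langle u,\vec f\,\rangle$ and $\n u\le b$. Also $u$ lies in the range of $\Lambda^{CT_0}$, and $\n u_{H^k}\ll_kL^kb$.

Let $t\ge t_0$, and let $g$ lie outside the support of $\one_t$. By (R1), $g=\gamma x$ with $\gamma\in\Gamma_1$, $x\in\mathcal C(H)$, and $\alpha_i(H)\ge ct$ for some $i$. Then $u_P(g)=0$ for $P=\gamma P_i\gamma^{-1}$, by (T1). Every point of $(\Gamma\cap N_P)\bs N_P$ is represented by a product of at most $V$ elements of $\gamma U\gamma^{-1}$, where $U\subset N_{P_i}$ is a fixed compact set. The set $x^{-1}Ux$ lies within $O(e^{-ct})$ of $e$. Hence $|u(g)|=|u(g)-u_P(g)|$ is at most $CVe^{-ct}$ times the maximum of $|\nabla u|$ on the unit ball around $g$.

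Apply the Sobolev inequality on that ball in $G$, and integrate over $g$. This gives $\n{(1-\one_t)u}\ll L^CVe^{-ct}b$. Splitting $\langle u,\vec f\,\rangle$ into shells, we find
\[
b\le\n{\one_{t_0}\vec f\,}+C\sum_{t\in t_0+\Z_{\ge0}}L^CVe^{-ct}(Lt)^m\n{\vec f\,}_{(m)}.
\]
If the constant in $t_0$ is large, the last term can be absorbed by \eqref{eq:conc}. Thus $\n{\vec f\,}_{(m)}\ll\n{\one_{t_0}\vec f\,}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:disc}}
Write $\mathcal N$ for the supremum in the theorem. First let $h$ be any continuous self-adjoint function with $|h|\le\Xi\chi_R$. Let $e_L$ be the projection onto the $K$-types with $\Delta_K\le L^2$. It commutes with $\one_t$. Let $E=\bigoplus e_L\pi_j$ be a homogeneous finite sum with $\n{\zeta_j}\ll L$. Proposition~\ref{prop:growth} applies to it, with $CL$ in place of $L$. In particular, $f\mapsto\n{\one_{t_0}\vec f\,}$ is a Hilbert norm on $E$.

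The operator $e_Lh$ preserves $E$ and is self-adjoint for the $L^2$ norm. So the square of its Hilbert--Schmidt norm is the sum of the squares of its eigenvalues. By Schur's inequality, this sum is at most the square of its Hilbert--Schmidt norm for any other Hilbert norm on $E$. We use the norm $\n{\one_{t_0}\vec f\,}$. Since $e_Lh$ commutes with functions of $\zeta$, and
\[
\one_{t_0}e_Lh\vec f=e_L(\one_{t_0}\circ h)\one_{t_0+CR}\vec f,
\]
Proposition~\ref{prop:growth} gives
\[
\n{e_Lh|_E}_2\ll(L(t_0+R))^C\n{\one_{t_0}\circ h}_2\ll L^{C_1}(R+\log2V)^{C_1}\mathcal N
\]
for a constant $C_1$. This bound does not depend on the number of summands of $E$.

Let $\Pi_L$ be the projection onto the part of the discrete spectrum on which $\Delta\le L^2$. By Nelson's estimate, only representations with $\n{\zeta_\pi}\ll L$ contribute to it, and $\Pi_L\le e_L$. Hence
\[
\n{\Pi_Lh\Pi_L}_2\ll L^{C_1}(R+\log2V)^{C_1}\mathcal N .
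\]
Splitting $h$ into its self-adjoint and skew-adjoint parts removes the assumption of self-adjointness.

Finally, take $k_0>C_1$ even, and let $h$ be dominated at radius $R$. Apply the last bound to $(1+\Delta)^{k_0/2}*h*(1+\Delta)^{k_0/2}$. On the discrete spectrum, the block of $h$ between the ranges $1+\Delta\asymp L^2$ and $1+\Delta\asymp L'^2$ then has Hilbert--Schmidt norm $O((LL')^{C_1-k_0}(R+\log2V)^{C_1}\mathcal N)$. Sum over dyadic $L$ and $L'$. \qed

\section{Non-Backtracking Operators for Real Groups}\label{sec:nb}

In this section we prove Theorem~\ref{thm:nb}. Let $\n{\zeta_\pi}\le L$ and $p=p(\pi)>2$.

\subsection{An Invariant Functional}
By the $L^p$ criterion for matrix coefficients \cite[Theorem 8.48]{Kn}, there are a fundamental coweight $\omega$ of the real root system and a leading exponent $\nu-\rho$ of $\pi$ such that $\mu=(\nu-\rho)(\omega)$ has real part $-2\rho(\omega)/p$. Put $a_t=e^{t\omega}$, so that $|e^{\mu t}|=e^{-l(a_t)/p}$. Let $G_\omega$ be the centralizer of $\omega$. Let $\fn$ and $\bar\fn$ be the sums of the positive and of the negative eigenspaces of $\operatorname{ad}\omega$, and put $\bar Q=G_\omega\exp\bar\fn$.

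Let $\pi_K$ be the space of $K$-finite vectors. Leading exponents are weights of $\fa$ on $\pi_K/\bar\fn_{\min}\pi_K$ \cite{CM}. So $\mu$ is an eigenvalue of $\omega$ on $\pi_K/\bar\fn\pi_K$, which is a Harish-Chandra module for $G_\omega$. Take an irreducible quotient on which $\omega$ acts by $\mu$. Its infinitesimal character is $O(L)$, so it has a $(K\cap G_\omega)$-type of size $O(L)$.

Taking a coordinate in that type, we get a functional $\lambda\ne0$ on $\pi_K$. It vanishes on $\bar\fn\pi_K$, satisfies $\lambda\pi(\omega)=\mu\lambda$, and is an eigenvector of the Laplacian $\Delta_\omega$ of $G_\omega$ with eigenvalue $O(L^2)$. By Frobenius reciprocity and the Casselman--Wallach theorem \cite[Chapter 11]{Wa}, $\lambda$ extends continuously to the smooth vectors.

Let $\beta$ be the convolution of $\vartheta(\Delta_\omega/(CL)^2)$ with a fixed smooth compactly supported probability measure on $\exp\bar\fn$. This is a smooth measure on $\bar Q$, with bounded support, which depends only on $\omega$ and $L$. For every smooth vector $v$,
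\begin{equation}\label{eq:eigen}
|\lambda(\pi(\beta*\delta_{a_t})v)|\ge\tfrac12e^{-l(a_t)/p}|\lambda(v)|.
\end{equation}
Using $\mathfrak g=\operatorname{Lie}(\bar Q)\oplus\fn$, move a monomial $D\in U(\mathfrak g)$ across $\beta$ and then across $a_t$. This gives a finite sum
\begin{equation}\label{eq:move}
D*\beta*\delta_{a_t}=\sum_ie^{-n_it}\,\beta_i*\delta_{a_t}*D_i,\qquad\deg D_i\le\min(n_i,\deg D).
\end{equation}
Here the $D_i$ are monomials in root vectors of $\fn$. The $\beta_i$ are smooth measures on the support of $\beta$, independent of $t$, with $C^k$ norms $O_{D,k}(L^{C+k+\deg D})$.

Put $n_*=\lceil\rho(\omega)\rceil+1$. We claim that $\lambda$ is bounded on $H^{n_*}$. By continuity it is bounded on some $H^{s'}$. Let $v$ lie in the spectral subspace $e^{2t}\le1+\Delta<e^{2t+2}$. Then \eqref{eq:move} gives $\n{\pi(\beta*\delta_{a_t})v}_{H^{s'}}\ll_{L,s'}\n v$. By \eqref{eq:eigen}, $|\lambda(v)|\ll_{\lambda,L}e^{\rho(\omega)t}\n v$. Summing over $t=0,1,2,\dots$ proves the claim.

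\subsection{Completing the Proof of Theorem~\ref{thm:nb}}
Fix a parametrix $\delta_e=b_1*(1+\Delta)^j+b_2$ with $b_1,b_2\in C_c^{2k_0}(G)$, and put $s=n_*+2j$. Choose a smooth $v$ with $\n v_{H^s}=1$ such that $|\lambda(v)|$ is at least half the norm of $\lambda$ on $H^s$. This norm then cancels from \eqref{eq:eigen}. By \eqref{eq:move} we are left with
\[
e^{-l(a_t)/p}\ll\n{\pi(\beta*\delta_{a_t})v}_{H^s}\ll\sum_ie^{-n_it}\n{\pi(\beta_i*\delta_{a_t})\pi(D_i)v},
\]
where the sum has $O(1)$ terms and the constants do not depend on $\pi$.

The terms with $n_i\ge n_*$ contribute $O(L^Ce^{-t}e^{-l(a_t)/p})$, which is negligible for $t\ge C\log L$. In the other terms $\deg D_i<n_*$, so $\pi(D_i)v=\pi(b_1)v_1+\pi(b_2)v_2$ with $\n{v_1},\n{v_2}\ll1$. Therefore one of the functions $h_0=\beta_i*\delta_{a_t}*b$, with $b\in\{b_1,b_2\}$, satisfies
\[
\n{\pi(h_0)}\gg e^{-l(a_t)/p}.
\]
As $\omega$ varies there are $O(1)$ such functions, and they depend only on $L$ and $t$.

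It remains to bound $D*h_0*D'$ for $\deg D,\deg D'\le k_0$. By \eqref{eq:move}, applied to $\beta_i$, this is a sum of $O(1)$ functions $\beta'*\delta_{a_t}*b'$. Here $\beta'$ has density $O(L^C)$ on $\bar Q$, the function $b'$ is $O(1)$, and both are supported in a fixed compact symmetric set $B$. The value of such a function at $g$ is
\[
\ll L^C\vol_{\bar Q}(\bar Q\cap gBa_t^{-1})\le L^C\vol_{\bar Q}\big(a_t(\bar Q\cap B^2)a_t^{-1}\big)\ll L^Ce^{-l(a_t)},
\]
where $\vol_{\bar Q}$ is the left Haar measure. Its support lies in $\{l\le l(a_t)+C\}$.

Choose $t$ with $l(a_t)=R-C$. Since $e^{-R/2}\chi_R\le\Xi\chi_R$, the functions $h=L^{-C}e^{R/2}h_0$ are dominated at radius $R$. One of them satisfies $\n{\pi(h)}\ge L^{-C}e^{R(1/2-1/p)}$. \qed

\section*{Index}
\begin{itemize}
\item $V$, $c_\Gamma$, $S_\Gamma(R)$: the index, the number of fixed points, and the weighted count (Section 1).
\item $\zeta_\pi$, $M(L,\Gamma,p)$: the infinitesimal character and the sum of multiplicities (Section 1).
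\item $\chi_R$, $\n\cdot_p$, $r_0$: the indicator of a ball, the Schatten norm, and the rational rank (Section 3).
\item $\Delta$, $\vartheta$: the Laplacian and its smoothing function (Section 4).
\item $\mathcal C(H)$, $\one_t$, $\Lambda^T$: a cell, the sharp truncation, and Arthur's truncation (Section 4).
\end{itemize}

\end{document}
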